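\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{esint}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\A}{\mathcal A}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\big\langle #1\big\rangle}

\begin{document}

\title[Universal extinction profiles in the Stefan problem]{Universal extinction profiles\\ in the Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how ice disappears in the one-phase Stefan problem, without symmetry assumptions. At every singular point in a stratum $\Sigma_m$ with $m\le n-2$, we prove that the ice is asymptotic to a shrinking cylinder $\R^m\times\rho(t)E$ over an ellipsoid $E$, and we compute $\rho(t)$ up to a factor $1+o(1)$. If $E$ is normalized by its capacity, the rate depends only on the codimension $n-m$. In codimension two it is $2e^{-(1+\gamma)/2}\sqrt t\,e^{-\sqrt{|\log t|/2}}$, where $t$ is the remaining time and $\gamma$ is Euler's constant.

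We also obtain the optimal form of the Caffarelli--Friedman estimate for the temperature. This answers two questions of Fioravanti, Ros-Oton and Torres-Latorre.
\end{abstract}

\maketitle

\section{Introduction}

The one-phase Stefan problem models ice, kept at temperature zero, that melts in the surrounding water. The primitive in time $u$ of the temperature solves
\begin{equation}\label{eq:stefan}
u_t-\Delta u=-\chi_{\{u>0\}},\qquad u\ge0,\qquad u_t\ge0,\qquad u_t>0\ \text{ in }\{u>0\};
\end{equation}
see \cite{Duv73,FRS24}. The ice is the set $\{u=0\}$ and the temperature is $u_t$. By a \emph{solution} we mean a bounded function satisfying \eqref{eq:stefan} in $B_1\times(-1,1)\subset\R^n\times\R$, with $n\geq2$. The last condition in \eqref{eq:stefan} says that the water has positive temperature. It excludes stationary solutions, for which nothing melts.

Three facts about the free boundary $\p\{u>0\}$ form the background of this paper.
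\begin{itemize}
\item It is smooth outside a closed set $\Sigma$ of \emph{singular} points \cite{Caf77,KN77}.
\item If $(0,0)\in\Sigma$, then $r^{-2}u(rx,r^2t)$ converges as $r\downarrow0$ to a nonnegative quadratic form $p(x)$ with $\Delta p=1$ \cite{Bla06}. One writes $(0,0)\in\Sigma_m$ when $\dim\{p=0\}=m$.
\item At most points of the top stratum $\Sigma_{n-1}$, the solution has an expansion of infinite order \cite{FRS24}.
\end{itemize}

We are interested in the other strata. They describe a piece of ice that shrinks to a point ($m=0$), or a neck of ice that pinches off ($1\le m\le n-2$).

Herrero and Vel\'azquez \cite{HV97} constructed radial solutions in which, at time $-t$, the ice is a ball with radius of order
\[
\sqrt t\,e^{-\sqrt{|\log t|/2}}\quad\text{if }n=2,\qquad\qquad \sqrt t\,|\log t|^{-\frac1{n-2}}\quad\text{if }n\ge3;
\]
see \cite{HR19} for the corrected planar rate and its stability, and \cite{Zha24} for $n=3$. Recently, Kriventsov and Weiss \cite{KW26} treated all radial solutions, with one or two phases. They obtain the radius up to a factor $1+o(1)$ if $n\ge3$, and up to a factor $e^{o(\sqrt{|\log t|})}$ if $n=2$.

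Without symmetry, formal asymptotics predict ellipsoidal shapes \cite{AHV01,MKR03,MKR05}. The best rigorous estimates are due to Fioravanti, Ros-Oton and Torres-Latorre \cite{FRT26}. They show that near a point of $\Sigma_0$, and for every $\delta>0$, the free boundary at time $-t$ lies in the region
\begin{equation}\label{eq:FRT}
\begin{aligned}
c\,e^{-|\log t|^{\frac12+\delta}}&<|x|/\sqrt t<C\,e^{-|\log t|^{\frac12-\delta}}&&\text{if }n=2,\\
c\,e^{-|\log t|^{\delta}}&<|x|/\sqrt t<C\,|\log t|^{-\frac1{n-2}+\delta}&&\text{if }n\ge3,
\end{aligned}
\end{equation}
and they give weaker bounds in the intermediate strata. Here we find the exact asymptotic size and shape of the ice, for every solution and in every stratum $\Sigma_m$ with $m\le n-2$.

\subsection{The 2D case}

Throughout the paper, $\gamma$ is Euler's constant.

\begin{thm}\label{thm:2D}
Let $n=2$, and let $u$ be a solution with $(0,0)\in\Sigma_0$ and blow-up $p=\frac12(\mu_1x_1^2+\mu_2x_2^2)$. Set
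\[
|x|_E^2:=\frac{x_1^2}{4\mu_2^2}+\frac{x_2^2}{4\mu_1^2},\qquad\quad \rho_2(t):=2e^{-\frac{1+\gamma}2}\sqrt t\,e^{-\sqrt{|\log t|/2}}.
\]
There is $r_\circ>0$ such that, for every $\eps>0$ and all sufficiently small $t>0$,
\[
\big\{|x|_E\le(1-\eps)\rho_2(t)\big\}\subset\{u(\cdot,-t)=0\}\cap B_{r_\circ}\subset\big\{|x|_E\le(1+\eps)\rho_2(t)\big\}.
\]
In particular, near the origin $\{u=0\}=\{t\le\Gamma(x)\}$, where
\[
\Gamma(x)=-\Big(\frac{e^\gamma}4+o(1)\Big)|x|_E^2\,\exp\Big(2\big|\log|x|\big|^{1/2}\Big)\qquad\text{as }x\to0.
\]
\end{thm}

So the ice becomes an ellipse, and the mean of its two semi-axes is asymptotically the same for all solutions. We are not aware of an earlier proof of the constant in $\rho_2$, even for radial solutions.

\subsection{Higher dimensions and intermediate strata}

Let $(0,0)\in\Sigma_m$ and $k:=n-m\ge2$. We choose coordinates $x=(x',x'')\in\R^m\times\R^k$ in which $p$ is a positive definite form in $x''$. Up to dilations, there is exactly one centered ellipsoid $E\subset\R^k$ whose Newtonian potential equals a constant minus $p$ on $E$. We normalize $E$ so that it has the capacity of the unit ball (the logarithmic capacity if $k=2$). Explicit formulas are in Section~\ref{ss:ellipsoid}. We keep $\rho_2$ as above, and for $k\ge3$ we set
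\[
\rho_k(t):=\sqrt t\,\Big(\frac{\kappa_k}{|\log t|}\Big)^{\frac1{k-2}},\qquad\quad\kappa_k:=\frac{2(4\pi)^{k/2}}{(k-2)^2\,|\mathbb S^{k-1}|}.
\]
The following is our main result.

\begin{thm}\label{thm:main}
Let $u$ be a solution with $(0,0)\in\Sigma_m$, where $0\le m\le n-2$, and let $k=n-m$. There is $r_\circ>0$ such that, for every $\eps\in(0,1)$, every $R>0$ and all sufficiently small $t>0$,
\[
(1-\eps)\rho_k(t)E\ \subset\ \big\{x''\,:\,|x''|<r_\circ,\ u(x',x'',-t)=0\big\}\ \subset\ (1+\eps)\rho_k(t)E
\]
for all $|x'|\le R\sqrt t$.
\end{thm}

For $m=0$ this replaces \eqref{eq:FRT} by an asymptotic equality, and for radial solutions with $n\geq3$ it gives back the one-phase case of \cite{KW26}. For $1\le m\le n-2$, matching upper and lower bounds were not expected in \cite{FRT26}. The theorem shows that there is in fact a single behavior. For example, in $\R^3$ a point of $\Sigma_0$ has the rate $4\sqrt{\pi t}/|\log t|$, while at a point of $\Sigma_1$ the neck closes exactly like a planar ellipse.

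We do not estimate the speed of convergence to the profile, and our results do not concern the top stratum.

\subsection{Optimal regularity of the temperature}

Let $Q_r:=B_r\times(-r^2,0]$ and
\[
\omega_2(r):=|\log r|^{1/2}e^{-2\sqrt{|\log r|}},\qquad\qquad\omega_k(r):=|\log r|^{-\frac2{k-2}}\quad(k\ge3).
\]
Caffarelli and Friedman \cite{CF79} bounded the temperature in $Q_r$, around a free boundary point, by $Ce^{-|\log r|^{1/2-\delta}}$ if $n=2$ and by $C|\log r|^{-\frac2{n-2}+\delta}$ if $n\ge3$. Whether $\delta$ can be removed is asked in \cite[(1.2) and (1.3)]{FRT26}. The answer is yes.

\begin{thm}\label{thm:modulus}
Let $u$ be a solution with $u(0,0)=0$. Then
\[
u_t\le C\,\omega_n(r)\quad\text{in }Q_r,\qquad\text{for all }r\in(0,\tfrac14),
\]
where $C$ depends only on $n$ and $\|u\|_{L^\infty}$.
\end{thm}

In the plane, a modulus of the form $e^{-c\sqrt{|\log r|}}$ with an unspecified $c>0$ has been obtained for the two-phase problem by Liao \cite{Lia}. In that dimension the point of Theorem~\ref{thm:modulus} is the exact exponent and prefactor. Indeed, our last result shows that the bound is attained at \emph{every} point of $\Sigma_0$. It also gives the sharp form of the expansion in \cite[Theorem 3.1]{FRT26} for all $m\le n-2$.

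\begin{thm}\label{thm:expansion}
In the setting of Theorem~\ref{thm:main}, there is an explicit constant $A_p>0$, depending only on $p$, such that as $r\downarrow0$
\[
\frac{u(rx,r^2t)-p(rx)}{r^2\omega_k(r)}\longrightarrow A_p\Big(t+\frac{|x''|^2}{2k}\Big)\qquad\text{in }L^2_{\rm loc}(\R^n\times(-\infty,0]).
\]
Moreover, $\sup_{Q_r}u_t=(A_p+o(1))\,\omega_k(r)$ and $\sup_{Q_r}|u-p|\asymp r^2\omega_k(r)$.
\end{thm}

\subsection{Ideas of the proofs}

We start from the result of Figalli, Ros-Oton and Serra \cite{FRS24} that, at small scales, $u-p$ is close to a quadratic caloric polynomial. We describe this polynomial by its amplitude $\alpha$ and by an $m\times m$ matrix $S$, which measures how the thickness of the ice varies along the axis $\{x''=0\}$.

First, we trap $u$ near the axis between two stationary solutions with ellipsoidal contact sets, using a barrier that goes back to Caffarelli \cite{Caf77,Caf78}. This determines the cross-sections of the ice in terms of $\alpha$ and $S$. Ellipsoidal cross-sections near singular points also appear in the elliptic obstacle problem \cite{ESW22}.

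Next, we project the equation onto the quadratic Hermite polynomials, as is customary in blow-up problems \cite{FK92,HV97}. This gives differential equations for $\alpha$ and $S$. The key observation is that $S$ is monotone to leading order, and for $k\ge3$ this forces $S\to0$.

For $k=2$, every $S\ge0$ is an equilibrium to leading order, and the constant in $\rho_2$ is not visible at that order either. We therefore test the equation against two functions with a logarithmic singularity on the axis. The signs of $u_t$ and of $u$ on the axis give two differential inequalities in opposite directions. Their difference is a covariance, which forces $S\to0$. After that they agree to second order, and they determine the constant.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects the known results that we use. Sections~\ref{sec:expansion} and~\ref{sec:sections} introduce $\alpha$ and $S$ and describe the ice in terms of them. Section~\ref{sec:dynamics} studies their evolution and settles the case $k\ge3$, and Section~\ref{sec:two} settles the case $k=2$. The main results are proved in Section~\ref{sec:main}.

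\section{Preliminaries}\label{sec:prelim}

\subsection{Setting}

We write $H:=\p_t-\Delta$ and $Q_r(x,t):=B_r(x)\times(t-r^2,t]$. We fix a cutoff $\zeta\in C_c^\infty(B_{1/2})$ with $0\le\zeta\le1$ and $\zeta=1$ in $B_{1/4}$. For a function $\phi$ of $y=(\xi,\eta)\in\R^m\times\R^k$ we set
\[
\av\phi:=\int_{\R^n}\phi\,G\,dy,\qquad G(y):=(4\pi)^{-n/2}e^{-|y|^2/4},\qquad\LL\phi:=\Delta\phi-\tfrac12y\cdot\nabla\phi.
\]
The operator $\LL$ is symmetric with respect to $G\,dy$, and $(\LL+1)(y_iy_j-2\delta_{ij})=0$. Integration by parts gives
\begin{equation}\label{eq:ibp}
\Av{(y_i^2-2)\phi}=2\av{y_i\p_i\phi}=4\av{\p_{ii}\phi}.
\end{equation}

\subsection{The parabolic obstacle problem}

\begin{thm}\label{thm:known}
Let $u$ be a solution.
\begin{itemize}
\item[(i)] \emph{(\cite{Caf77,CF79})} The function $u_t$ is continuous, and $|D^2u|+u_t\le C(n,\|u\|_{L^\infty})$ in $Q_{1/2}$.
\item[(ii)] \emph{(\cite[Proposition 3.7]{FRS24})} There is $C$, depending on $u$, such that $D^2u\ge-Cu_t\,\mathrm{Id}$ in $Q_{1/2}$.
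\end{itemize}
\end{thm}

If $u_1,u_2\ge0$ solve $Hu_i=-\chi_{\{u_i>0\}}$, then $H(u_1-u_2)\le0$ in the open set $\{u_1>u_2\}$. Hence
\begin{equation}\label{eq:sub}
(u_1-u_2)_+\ \text{ and }\ |u_1-u_2|\ \text{ are subcaloric.}
\end{equation}
In particular $|u-p|$ is subcaloric, and so is $u_t$, as a limit of nonnegative difference quotients. We will often use that nonnegative subcaloric functions satisfy $\sup_{Q_r}\phi\le C\fint_{Q_{2r}}\phi$.

\subsection{The second blow-up}

For $(0,0)\in\Sigma_m$ let
\[
w:=u-p,\qquad\sigma(r):=r^{-2}\Big(\fint_{Q_r}w^2\Big)^{1/2}.
\]
Then $\sigma(r)\to0$ as $r\downarrow0$. Also $\sigma(r)>0$, because $u_t\not\equiv0$ in $Q_r$.

\begin{prop}[{\cite[Corollary 5.9 and Proposition 6.7]{FRS24}}]\label{prop:FRS}
Let $m\le n-2$. Every sequence $r_j\downarrow0$ has a subsequence along which
\[
\frac{w(r_jx,r_j^2t)}{r_j^2\sigma(r_j)}\longrightarrow q=At+\nu|x''|^2-x'\cdot Nx'\qquad\text{in }L^2_{\rm loc}(\R^n\times(-\infty,0]).
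\]
Here $A\ge0$, $\nu\ge0$, the matrix $N$ is symmetric, $q$ is caloric, and $\fint_{Q_1}q^2=1$.
\end{prop}

The statement in \cite{FRS24} (see also \cite[Section 2]{FRT26}) normalizes by a Gaussian norm. Since the limit there is not zero, this only changes $q$ by a positive factor.

\subsection{Ellipsoidal solutions}\label{ss:ellipsoid}

Given $a_1,\dots,a_k>0$, let
\[
E:=\Big\{z\in\R^k:\sum_i\frac{z_i^2}{a_i^2}\le1\Big\},\qquad V:=a_1\cdots a_k,\qquad D(\tau):=\prod_i(a_i^2+\tau)^{1/2}.
\]
By the classical formula for the potential of a homogeneous ellipsoid (see for instance \cite{DF86}), the function
\[
W(z):=\frac V4\int_0^\infty\Big(\sum_i\frac{z_i^2}{a_i^2+\tau}-1\Big)_+\frac{d\tau}{D(\tau)}
\]
solves $\Delta W=\chi_{\{W>0\}}$ in $\R^k$, and $\{W=0\}=E$. We want its quadratic part to be $p=\frac12\sum\mu_iz_i^2$, that is,
\begin{equation}\label{eq:mu}
\mu_i=\frac V2\int_0^\infty\frac{d\tau}{(a_i^2+\tau)D(\tau)},\qquad i=1,\dots,k.
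\end{equation}
The right-hand sides are invariant under dilations of $E$, and they add up to $1$.

For $k=2$, \eqref{eq:mu} reads $\mu_1=a_2/(a_1+a_2)$. For $k\ge3$, it is the Lagrange condition for minimizing $\int_0^\infty d\tau/D$, a strictly convex function of $(a_i^2)_i$, on the simplex $\sum\mu_ia_i^2=1$. The minimum is interior, since on the boundary either the function or its inward slope is infinite. So in all cases \eqref{eq:mu} determines $E$ up to dilations. We fix the scale by
\[
a_1+a_2=2\quad\text{if }k=2,\qquad\qquad\int_0^\infty\frac{d\tau}{D(\tau)}=\frac2{k-2}\quad\text{if }k\ge3.
\]
This is the normalization by capacity. For $k=2$ it gives $a_1=2\mu_2$ and $a_2=2\mu_1$.

By \eqref{eq:mu},
\[
p(z)-W(z)=\frac V4\int_0^\infty\min\Big\{1,\sum_i\frac{z_i^2}{a_i^2+\tau}\Big\}\frac{d\tau}{D(\tau)}.
\]
If $k\ge3$, this is bounded and tends to $\frac V{2(k-2)}$ at infinity. If $k=2$, it equals $\frac V2\log(1+|z|)+O(1)$. We therefore define
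\[
W_\lambda(x):=\lambda^2W(x''/\lambda),\qquad\quad\A(\lambda):=\begin{cases}\frac V2\lambda^2\log\frac1\lambda&\text{if }k=2,\\[3pt] \frac V{2(k-2)}\lambda^2&\text{if }k\ge3.\end{cases}
\]
Then $W_\lambda$ is a stationary solution of $HW_\lambda=-\chi_{\{W_\lambda>0\}}$ with contact set $\R^m\times\lambda E$. For every $b>0$,
\begin{equation}\label{eq:Wlimit}
\frac{W_{b\lambda}-p}{\A(\lambda)}\longrightarrow-b^2\qquad\text{in }L^1_{\rm loc}(\R^n),\quad\text{as }\lambda\downarrow0.
\end{equation}

\section{Expansion of solutions at singular points}\label{sec:expansion}

In Sections~\ref{sec:expansion}--\ref{sec:two} we fix a solution with $(0,0)\in\Sigma_m$ and $m\le n-2$. Constants may depend on $u$. We use the variables
\[
t=-r^2=-e^{-s},\qquad x=ry,\qquad y=(\xi,\eta).
\]
The variable $s$ is always large, $o(1)$ refers to $s\to\infty$, and a dot denotes $d/ds$. Relations involving derivatives in $s$ are meant almost everywhere.

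Define
\[
v(y,s):=r^{-2}(\zeta w)(x,t),\qquad\Theta(y,s):=(\zeta u_t)(x,t),\qquad f(y,s):=H(\zeta w)(x,t).
\]
The function $f$ is bounded, and it is the characteristic function of the ice where $|x|<\frac14$. A direct computation gives
\begin{equation}\label{eq:v}
v_s=\LL v+v+f,\qquad\qquad\Theta=\Delta v+f.
\end{equation}

\begin{lem}\label{lem:growth}
There is $r_0>0$ such that $\sigma(R)\le C(R/r)^{1/2}\sigma(r)$ for $0<r\le R\le r_0$. Moreover, for all $y\in\R^n$,
\[
|v(y,s)|\le C\sigma(r)(1+|y|)^3,\qquad0\le\Theta(y,s)\le C\sigma(r)(1+|y|).
\]
\end{lem}

\begin{proof}
The limits in Proposition~\ref{prop:FRS} are $2$-homogeneous. Hence $\sigma(\kappa r)/\sigma(r)\to1$ as $r\downarrow0$, uniformly for $\kappa\in[1,2]$. The first claim follows by iteration. In particular $\sigma(r)\ge cr^{1/2}$.

Since $|w|$ and $u_t=w_t$ are subcaloric,
\begin{equation}\label{eq:sup}
\sup_{Q_R}|w|\le CR^2\sigma(2R),\qquad\sup_{Q_R}u_t\le C\fint_{Q_{2R}}w_t\le CR^{-2}\sup_{Q_{2R}}|w|.
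\end{equation}
Take $R=r(2+|y|)$. If $R\le r_0/4$, the bounds follow from \eqref{eq:sup} and the first claim. Otherwise $2+|y|\ge c/r$, and they follow from $|v|\le Cr^{-2}$, $\Theta\le C$ and $\sigma(r)\ge cr^{1/2}$.
\end{proof}

Our main unknowns are the number and the symmetric $m\times m$ matrix
\[
\alpha(s):=\av{\Delta v},\qquad\qquad S(s):=-\frac{\av{D^2_\xi v}}{2\alpha(s)}.
\]
By \eqref{eq:ibp}, both $\alpha$ and $\alpha S$ are obtained by integrating $v$ against polynomials. In particular they are locally Lipschitz. For a symmetric matrix $S$ we write
\[
q_S(x,t):=t-x'\cdot Sx'+\frac{1+2\tr S}{2k}|x''|^2,\qquad g_S(\xi):=-q_S(\xi,0,-1)=1+\xi\cdot S\xi,
\]
and we abbreviate $g=g_{S(s)}$. When $m=0$ there is no matrix, and $g\equiv1$.

\begin{prop}\label{prop:blowup}
For large $s$ we have $c\sigma(r)\le\alpha(s)\le C\sigma(r)$ and $|S(s)|\le C$. If $s_j\to\infty$ and $S(s_j)\to S_*$, then
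\[
\frac{w(r_jx,r_j^2t)}{r_j^2\alpha(s_j)}\longrightarrow q_{S_*}
\]
in $L^2_{\rm loc}(\R^n\times(-\infty,0])$, and locally smoothly in $\{x''\ne0,\ t\le0\}$.
\end{prop}

\begin{proof}
Let $q$ be a limit as in Proposition~\ref{prop:FRS}. On compact subsets of $\{x''\neq0\}$ the rescalings of $u$ are eventually positive. So the rescalings of $w$ are caloric there, and they converge smoothly. By Lemma~\ref{lem:growth} and dominated convergence,
\[
\alpha(s_j)/\sigma(r_j)\to\Delta q=A,\qquad\av{D_\xi^2v(\cdot,s_j)}/\sigma(r_j)\to-2N.
\]
Since $p$ does not depend on $x'$, Theorem~\ref{thm:known}(ii) gives $D^2_{x'}w\ge-Cw_t\,\mathrm{Id}$. In the limit, $2N\le CA\,\mathrm{Id}$. On the other hand, $A=2k\nu-2\tr N$ and $\nu\ge0$, so $\tr N\ge-A/2$. Together these give $|N|+\nu\le CA$. The normalization of $q$ then yields $c\le A\le C$, with constants independent of the subsequence. Finally, $S(s_j)\to N/A$ and $q/A=q_{N/A}$. All the claims follow.
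\end{proof}

We define the small number $\lambda(s)>0$, which will be the radius of the ice in the variable $\eta$, by
\[
\A(\lambda(s))=\alpha(s).
\]
The quotient $\A(\lambda)/\lambda$ is increasing and small for small $\lambda$. So Lemma~\ref{lem:growth} and Proposition~\ref{prop:blowup} give
\begin{equation}\label{eq:slow}
\lambda(s)\ge ce^{-s/4},\qquad\quad\lambda(s')\le Ce^{(s-s')/4}\lambda(s)\quad\text{for large }s'\le s.
\end{equation}

\section{The cross-sections of the ice}\label{sec:sections}

The next lemma turns a strict inequality between second blow-ups into an exact ordering of solutions. The barrier in its proof is Caffarelli's. Variants of it are used in \cite{FRS24,FRT26}.

\begin{lem}\label{lem:comparison}
Let $u_j,\tilde u_j\ge0$ solve $Hu=-\chi_{\{u>0\}}$ in an open set $U\subset\R^{n+1}$, and let $0<\alpha_j\to0$. Assume that
\[
\frac{u_j-p}{\alpha_j}\to q\quad\text{and}\quad\frac{\tilde u_j-p}{\alpha_j}\to\tilde q\qquad\text{in }L^1_{\rm loc}(U),
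\]
where $q$ and $\tilde q$ are continuous. If $q<\tilde q$ at a point of $U$, then $u_j\le\tilde u_j$ in a fixed neighborhood of this point for all large $j$.
\end{lem}

\begin{proof}
We shrink $U$ around the given point, so that $\tilde q-q\ge2\delta>0$ in a neighborhood of $\overline U$. By \eqref{eq:sub}, the functions $|u_j-p|$, $|\tilde u_j-p|$ and $(u_j-\tilde u_j)_+/\alpha_j$ are subcaloric. They tend to zero in $L^1$, and hence uniformly in $U$. In particular $u_j\le K$ in $U$ for some constant $K$.

Choose $\varrho>0$ such that $\overline{Q_\varrho(x_1,t_1)}\subset U$ for all $(x_1,t_1)$ near the given point, and let $\kappa:=\varrho^2/(4n+2)$. On compact subsets of $\{p>0\}$, the function $(\tilde u_j-u_j)/\alpha_j$ is eventually caloric, so it converges uniformly. Thus, for large $j$,
\[
\tilde u_j-u_j\ge\delta\alpha_j\quad\text{in }U\cap\{u_j\ge\kappa\},\qquad\quad\tilde u_j-u_j\ge-\delta\alpha_j\kappa/K\quad\text{in }U.
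\]
In $Q_\varrho(x_1,t_1)$ consider
\[
\psi:=\tilde u_j-u_j+\frac{\delta\alpha_j}K\Big(\frac{|x-x_1|^2+t_1-t}{2n+1}-u_j\Big).
\]
We have $H\psi\ge0$ in $\{u_j>0\}$ and $\psi\ge0$ on $\{u_j=0\}$. On the parabolic boundary of the cylinder, the fraction in the bracket is at least $2\kappa$. So $\psi\ge0$ there, by the first inequality above where $u_j\ge\kappa$, and by the second where $u_j<\kappa$. The maximum principle gives $\psi(x_1,t_1)\ge0$, and therefore $\tilde u_j(x_1,t_1)\ge u_j(x_1,t_1)$.
\end{proof}

Given $r_\circ\in(0,\frac18)$, the rescaled cross-sections of the ice are
\[
\Lambda(\xi,s):=\big\{z\in\R^k\,:\,|r\lambda z|<r_\circ,\ \ u(r\xi,r\lambda z,-r^2)=0\big\}.
\]

\begin{prop}\label{prop:sections}
If $r_\circ$ is small enough, the following hold.
\begin{itemize}
\item[(a)] Let $\eps,R>0$. For all large $s$ and all $|\xi|\le R$,
\[
\Lambda(\xi,s)\subset\big(g(\xi)_++\eps\big)^{1/2}E,\qquad\text{and}\qquad\Lambda(\xi,s)\supset\big(g(\xi)-\eps\big)^{1/2}E\ \text{ if }g(\xi)>\eps.
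\]
\item[(b)] For all large $s$ and all $|\xi|<r_\circ/r$, we have $|z|\le C(1+|\xi|)^2$ on $\Lambda(\xi,s)$.
\end{itemize}
\end{prop}

\begin{proof}
Since $w=o(|x|^2+|t|)$, for small $r_\circ$ we have
\begin{equation}\label{eq:cone}
|x''|^2\le|x'|^2+|t|\qquad\text{on }\{u=0\}\cap Q_{4r_\circ}.
\end{equation}

(a) Suppose that one of the inclusions fails along $s_j\to\infty$ and $|\xi_j|\le R$. We may assume that $\xi_j\to\xi_*$ and $S(s_j)\to S_*$. Put $g_*:=g_{S_*}(\xi_*)$, $\lambda_j:=\lambda(s_j)$ and $u_j(x,t):=r_j^{-2}u(r_jx,r_j^2t)$. We compare $u_j$ with $W_{b\lambda_j}$ near the point $(\xi_*,0,-1)$, using Lemma~\ref{lem:comparison} with $\alpha_j=\alpha(s_j)$. By Proposition~\ref{prop:blowup} and \eqref{eq:Wlimit}, the two limits take the values $-g_*$ and $-b^2$ at this point.

For $b^2=(g_*)_++\eps/2$ we get $W_{b\lambda_j}\le u_j$ in a fixed neighborhood of the point. By \eqref{eq:cone} and the convergence $u_j\to p$, this neighborhood eventually contains $(\xi_j,\lambda_jz,-1)$ for all $z\in\Lambda(\xi_j,s_j)$. Hence $\Lambda(\xi_j,s_j)\subset bE$, and the first inclusion holds for large $j$.

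So it is the second inclusion that fails, and then $g_*\ge\eps$. For $b^2=g_*-\eps/2$ we get $u_j\le W_{b\lambda_j}$ near the point. Hence $bE\subset\Lambda(\xi_j,s_j)$ for large $j$, a contradiction.

(b) By (a), there is $s_0$ such that $|z|\le C$ on $\Lambda(\xi',s')$ whenever $|\xi'|\le1$ and $s'\ge s_0$. Decreasing $r_\circ$ preserves this and (a), so we may assume that $2r_\circ^2\le e^{-s_0}$. Let $z\in\Lambda(\xi,s)$, and define $r'=e^{-s'/2}:=r(1+|\xi|^2)^{1/2}$. Then $s_0\le s'\le s$. Since $u_t\ge0$, the point $(r\xi,r\lambda(s)z)$ also belongs to the ice at the earlier time $-(r')^2$. As $|r\xi|\le r'$, we obtain $r\lambda(s)|z|\le Cr'\lambda(s')$. By \eqref{eq:slow}, $|z|\le C(r'/r)^{3/2}$.
\end{proof}

We can now compute Gaussian integrals over the ice. Let
\[
M(s):=(4\pi)^{-k/2}|E|\,\lambda^k,\qquad F(g):=g_+^{k/2},\qquad T(g):=\tfrac12g_+(\log g_+-1),
\]
where $T(g)=0$ for $g\le0$.

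\begin{cor}\label{cor:integrals}
For every polynomial $\psi(\xi,\eta)$,
\[
\av{f\psi}=M\Big(\Av{\psi(\xi,0)F(g)}+o(1)\Big).
\]
If $k=2$, then also
\[
\Av{f\psi\log(|\eta|/\lambda)}=M\Big(\Av{\psi(\xi,0)T(g)}+o(1)\Big).
\]
\end{cor}

\begin{proof}
The region $\max\{|\xi|,|\eta|\}\ge r_\circ/r$ contributes $O(e^{-c/r^2})$, which is $o(M)$ by \eqref{eq:slow}. In the remaining region we substitute $\eta=\lambda z$, so that $f=\chi_{\Lambda(\xi,s)}(z)$. Along any sequence with $S(s_j)\to S_*$, Proposition~\ref{prop:sections}(a) shows that this function converges almost everywhere to the characteristic function of $\{z\in(g_{S_*})_+^{1/2}E\}$. Part (b) allows us to use dominated convergence.

It remains to note that $|bE|=b^k|E|$, and that for $k=2$
\[
\int_{bE}\log|z|\,dz=|E|\,b^2\big(\log b-\tfrac12\big)=|E|\,T(b^2).
\]
To see this, write $z=\varrho(a_1\cos\vartheta,a_2\sin\vartheta)$. The mean over $\vartheta$ of $\log|a_1\cos\vartheta+ia_2\sin\vartheta|$ is $\log\frac{a_1+a_2}2=0$.
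\end{proof}

\section{Convergence to the cylinder}\label{sec:dynamics}

We first derive the equations for $\alpha$ and $S$. For a unit vector $e\in\R^m$ we write $S_{ee}=e\cdot Se$ and $\xi_e=e\cdot\xi$. When $k=2$, we understand that $F'(g)=\chi_{\{g>0\}}$.

\begin{prop}\label{prop:ode}
We have
\begin{equation}\label{eq:ode}
\dot\alpha=-M\big(\av{F'(g)}+o(1)\big),\qquad\quad\dot S_{ee}=-\frac M\alpha\big(\Psi_e(S)+o(1)\big),
\end{equation}
where $\Psi_e$ is a continuous function of $S$. Moreover, $\Psi_e(S)>0$ if $S_{ee}<0$, and also if $k\ge3$ and $S_{ee}>0$.
\end{prop}

\begin{proof}
We test \eqref{eq:v} with quadratic Hermite polynomials, and then use Corollary~\ref{cor:integrals}, \eqref{eq:ibp} and $\xi\cdot\nabla g=2(g-1)$. This gives
\begin{align*}
\dot\alpha=\tfrac14\Av{f\,(|y|^2-2n)}&=\tfrac M4\Big(\Av{(|\xi|^2-2m-2k)F(g)}+o(1)\Big)\\
&=M\Big(\Av{(g-1)F'(g)-\tfrac k2F(g)}+o(1)\Big).
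\end{align*}
Since $gF'(g)=\frac k2F(g)$, this is the first equation. In the same way,
\[
\frac d{ds}(\alpha S_{ee})=-\tfrac18\Av{f\,(\xi_e^2-2)}=-\tfrac M4\Big(\Av{F'(g)\,\xi_e\p_eg}+o(1)\Big).
\]
As $\p_{ee}g=2S_{ee}$, the second equation holds with
\[
\Psi_e(S):=\Av{F'(g)\big(\tfrac14\xi_e\p_eg-\tfrac12\p_{ee}g\big)}=-\frac12\int F'(g)\,\p_e(G\,\p_eg)\,dy.
\]
This is continuous in $S$, because $\{g_S=0\}$ is a null set for every $S$.

We now integrate by parts along the lines parallel to $e$. If $k\ge3$, we obtain
\[
\Psi_e(S)=\frac12\int_{\{g>0\}}F''(g)(\p_eg)^2\,G\,dy,
\]
which is positive when $S_{ee}\ne0$, since $g(0)=1$. If $k=2$, each line contributes the sum of $\frac12|\p_eg|\,G$ over the simple zeros of $g$ on it. When $S_{ee}<0$, there are two such zeros on every line that passes close to $\xi=0$.
\end{proof}

We will use the following elementary fact twice.

\begin{lem}\label{lem:Y}
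Let $Y$ be bounded and locally Lipschitz on $[s_0,\infty)$. Let $\eps>0$, and let $\kappa(s)>0$ satisfy $\int^\infty\kappa=\infty$.
\begin{itemize}
\item[(i)] If $\dot Y\le-\kappa$ on $\{Y>\eps\}$, then $\limsup Y\le\eps$.
\item[(ii)] If $\dot Y\le-\kappa$ on $\{Y<-\eps\}$, then $Y\ge-\eps$.
\end{itemize}
\end{lem}

\begin{proof}
In (i), $(Y-\eps)_+$ is nonincreasing and cannot stay positive forever. In (ii), if $Y<-\eps$ at some time, then this persists and $Y\to-\infty$.
\end{proof}

\begin{prop}\label{prop:first}
For every $k\ge2$, all limit points of $S(s)$ are nonnegative matrices. If $k\ge3$, then
\[
S(s)\to0\qquad\text{and}\qquad\lambda(s)=(1+o(1))\,(\kappa_k/s)^{\frac1{k-2}}.
\]
\end{prop}

\begin{proof}
We have $\alpha\to0$ and $|\dot\alpha|\le CM$, so $\int^\infty M/\alpha\,ds=\infty$. Fix $e$ and $\eps>0$. Since $S$ is bounded, Proposition~\ref{prop:ode} gives $c>0$ such that, for large $s$,
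\[
\dot S_{ee}\le-cM/\alpha\qquad\text{whenever }S_{ee}\le-\eps.
\]
By Lemma~\ref{lem:Y}(ii), $\liminf S_{ee}\ge0$. If $k\ge3$, the same inequality holds whenever $S_{ee}\ge\eps$, and Lemma~\ref{lem:Y}(i) gives $\limsup S_{ee}\le0$. Thus $S\to0$.

In that case \eqref{eq:ode} becomes $\dot\alpha=-(\frac k2+o(1))M$. Since $k|E|=V|\mathbb S^{k-1}|$, this reads
\[
\frac V{k-2}\,\lambda\dot\lambda=-(1+o(1))\frac{V|\mathbb S^{k-1}|}{2(4\pi)^{k/2}}\,\lambda^k.
\]
Equivalently, $\frac d{ds}\lambda^{2-k}=\kappa_k^{-1}+o(1)$, and we integrate.
\end{proof}

\section{Codimension two}\label{sec:two}

In this section $k=2$. Let $S_+$ be the positive part of the matrix $S$. By Proposition~\ref{prop:first}, $S-S_+\to0$. The averages in Corollary~\ref{cor:integrals} and Proposition~\ref{prop:ode} are continuous in $S$, so those formulas remain true if we redefine
\[
g:=1+\xi\cdot S_+\xi\ \ge1.
\]
We do so from now on.

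Let $L:=\log(1/\lambda)$. Then $\alpha=\frac V2Le^{-2L}$ and $M=\frac V4\lambda^2=\frac\alpha{2L}$. By \eqref{eq:ode}, $\dot\alpha=-(1+o(1))M$, and hence
\begin{equation}\label{eq:L}
\dot L=\frac{1+o(1)}{4L},\qquad\qquad L^2=(1+o(1))\frac s2.
\end{equation}
We need $L$ up to an additive error $o(1)$, which requires one more order in the equation.

\subsection{Two differential inequalities}

Set
\[
h:=1-\tfrac14|\eta|^2,\qquad\ell:=\log(|\eta|/\lambda)=L+\log|\eta|,\qquad c_0:=\log2-\tfrac\gamma2.
\]
Under $G\,dy$, the variable $|\eta|^2/4$ has the standard exponential distribution. The integrals $\int_0^\infty z^je^{-z}\log z\,dz$ equal $-\gamma$, $1-\gamma$ and $3-2\gamma$ for $j=0,1,2$. Therefore
\begin{equation}\label{eq:moments}
\av h=0,\qquad\av{\log|\eta|}=c_0,\qquad\av{h^2\log|\eta|}=c_0+\tfrac12.
\end{equation}
Define
\[
\beta:=-\av{hv},\qquad I:=\av{\ell\,\Delta v},\qquad J:=-\av{(h\ell+1)\,v}.
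\]
By \eqref{eq:ibp}, $\beta=\av{\Delta_\eta v}=\alpha(1+2\tr S)=\alpha\,(\av g+o(1))$. In particular $\beta\asymp\alpha$.

\begin{prop}\label{prop:two}
The functions $I$ and $J$ are locally Lipschitz, with $I=(1+o(1))\alpha L$ and $J=(1+o(1))\beta L$. Moreover,
\begin{align}
\frac d{ds}\log\frac IL&\ge-\frac1{2L}+\frac1{4L^2}\Big(2c_0-\av{\log g}+o(1)\Big),\label{eq:I}\\
\frac d{ds}\log\frac JL&\le-\frac1{2L}+\frac1{4L^2}\Big(2c_0-\frac{\av{g\log g}}{\av g}+o(1)\Big).\label{eq:J}
\end{align}
\end{prop}

\begin{proof}
\emph{Step 1.} We compute the size of $I$ and $J$. By Proposition~\ref{prop:blowup}, we have $\Theta/\alpha\to1$ and $v/\alpha-q_{S(s)}(\cdot,-1)\to0$ pointwise in $\{\eta\ne0\}$. Lemma~\ref{lem:growth} provides the bounds needed for dominated convergence. Thus
\[
\av\Theta=(1+o(1))\alpha,\qquad\av{\Theta\log|\eta|}=(c_0+o(1))\alpha.
\]
Also $\av{f\ell}=O(\alpha/L)$, by Corollary~\ref{cor:integrals}. Since $\Delta v=\Theta-f$, for almost every $s$ we get
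\begin{equation}\label{eq:Isize}
I=\av\Theta\,\big(L+c_0+o(1)\big).
\end{equation}
The Gaussian mean in $\xi$ of $q_S(\xi,\eta,-1)$ is $-(1+2\tr S)h=-(\beta/\alpha)h$. Hence, by \eqref{eq:moments},
\begin{equation}\label{eq:Jsize}
J=\beta L-\av{(h\log|\eta|+1)\,v}=\beta\,\big(L+c_0+\tfrac12+o(1)\big).
\end{equation}

\smallskip\noindent\emph{Step 2.} We prove \eqref{eq:I}. Taking the Laplacian in \eqref{eq:v} gives
\[
\p_s\Delta v=\LL\Theta+\tfrac12y\cdot\nabla f
\]
in the sense of distributions. We test this with $\ell_\delta:=L+\frac12\log(|\eta|^2+\delta^2)$, and obtain
\[
\frac d{ds}\av{\ell_\delta\Delta v}=\dot L\alpha+\av{\Theta\Delta\ell_\delta}-\tfrac12\Av{(\Theta+f)\,y\cdot\nabla\ell_\delta}-\Av{f\,\big(\tfrac n2-\tfrac{|y|^2}4\big)\ell_\delta}.
\]
Here $\Delta\ell_\delta\ge0$ has integral $2\pi$ on each plane $\{\xi=\text{const}\}$, and $y\cdot\nabla\ell_\delta\uparrow1$ as $\delta\downarrow0$. So the right-hand side is locally bounded in $s$, uniformly in $\delta$, and $I$ is locally Lipschitz. Because $\Theta\ge0$, we may drop the second term. Letting $\delta\downarrow0$,
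\[
\dot I\ge\dot L\alpha-\tfrac12\av\Theta-\Av{f\,\big[\tfrac12+\big(\tfrac n2-\tfrac{|y|^2}4\big)\ell\,\big]}.
\]
By Corollary~\ref{cor:integrals} and $n=m+2$, the last average is $M$ times
\[
\Av{\tfrac12g+T(g)}+\Av{\big(\tfrac m2-\tfrac{|\xi|^2}4\big)T(g)}+o(1).
\]
The first of these terms is $\frac12\av{g\log g}$. By \eqref{eq:ibp}, the second is $-\av{(g-1)T'(g)}=-\frac12\av{(g-1)\log g}$. Their sum is $\frac12\av{\log g}$. Using $M=\frac\alpha{2L}$ and $\dot L=O(1/L)$, we arrive at
\[
\dot I\ge\av\Theta\Big(\dot L-\frac12-\frac{\av{\log g}+o(1)}{4L}\Big).
\]
We divide by \eqref{eq:Isize} and subtract $\dot L/L$. The two terms containing $\dot L$ cancel up to $O(L^{-3})$, and \eqref{eq:I} follows.

\smallskip\noindent\emph{Step 3.} We prove \eqref{eq:J}. Let $\delta_0$ denote the Dirac mass in the variable $\eta$. We have $\LL\ell=2\pi\delta_0-\frac12$, $\LL h=-h$ and $2\nabla h\cdot\nabla\ell=-1$. Hence
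\[
(\LL+1)(h\ell+1)=2\pi\delta_0-\tfrac12h.
\]
The function $v$ is locally Lipschitz in $s$, and it is $C^{1,1}$ and compactly supported in $y$. So $J$ is locally Lipschitz, and \eqref{eq:v} gives
\[
\dot J=\big(\dot L-\tfrac12\big)\beta-2\pi\int_{\R^m}(vG)(\xi,0)\,d\xi-\av{f\,(h\ell+1)}.
\]
On the axis we have $p=0$ and $u\ge0$. Thus $v\ge0$ there, and we may drop the integral. By Corollary~\ref{cor:integrals},
\[
\av{f\,(h\ell+1)}=M\big(\av{T(g)+g}+o(1)\big)=\frac\beta{4L}\Big(1+\frac{\av{g\log g}}{\av g}+o(1)\Big).
\]
We divide by \eqref{eq:Jsize} and subtract $\dot L/L$, as before. The result is
\[
\frac d{ds}\log\frac JL\le-\frac1{2L}+\frac{c_0+\frac12}{2L^2}-\frac1{4L^2}\Big(1+\frac{\av{g\log g}}{\av g}+o(1)\Big),
\]
which is \eqref{eq:J}.
\end{proof}

\subsection{The exact rate}

\begin{prop}\label{prop:second}
If $k=2$, then
\[
S(s)\to0\qquad\text{and}\qquad\lambda(s)=(1+o(1))\,2e^{-\frac{1+\gamma}2}e^{-\sqrt{s/2}}.
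\]
\end{prop}

\begin{proof}
Let $Y:=\log(J/I)=\log(1+2\tr S_+)+o(1)$, which is bounded. Subtracting \eqref{eq:I} from \eqref{eq:J}, we find
\[
\dot Y\le-\frac{\mathcal D(S_+)+o(1)}{4L^2},\qquad\quad\mathcal D(S_+):=\frac{\av{g\log g}-\av g\av{\log g}}{\av g}.
\]
The numerator of $\mathcal D$ is the covariance of $g$ and $\log g$. It is positive unless $g$ is constant, that is, unless $S_+=0$. Given $\eps>0$, compactness and \eqref{eq:L} therefore give $c>0$ such that $\dot Y\le-c/s$ whenever $Y>\eps$ and $s$ is large. By Lemma~\ref{lem:Y}(i), $\limsup Y\le0$. Hence $S_+\to0$, and so $S\to0$.

It follows that $\av{\log g}\to0$, $\av{g\log g}\to0$ and $\beta/\alpha\to1$. Define large numbers $L_1(s)$ and $L_2(s)$ by
\[
\tfrac V2L_1e^{-2L_1}=I/L,\qquad\qquad\tfrac V2L_2e^{-2L_2}=J/L.
\]
Both right-hand sides equal $(1+o(1))\alpha$, so $L_i=L+o(1)$. Now \eqref{eq:I} reads
\[
\Big(2-\frac1{L_1}\Big)\dot L_1\le\frac1{2L_1}-\frac{c_0+o(1)}{2L_1^2}.
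\]
By \eqref{eq:L}, this implies
\[
\frac d{ds}\,2\big(L_1+c_0-\tfrac12\big)^2\le1+o(s^{-1/2}).
\]
Integrating, $2(L_1+c_0-\frac12)^2\le s+o(\sqrt s)$, that is, $L\le\sqrt{s/2}+\frac12-c_0+o(1)$. The same computation with \eqref{eq:J} and $L_2$ gives the opposite inequality. Since $\lambda=e^{-L}$ and $e^{c_0-1/2}=2e^{-(1+\gamma)/2}$, the proof is complete.
\end{proof}

\section{Proofs of the main results}\label{sec:main}

\subsection{Extinction profiles}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:first} and~\ref{prop:second}, $g\to1$ locally uniformly and $r\lambda(s)=(1+o(1))\rho_k(r^2)$. The theorem follows from Proposition~\ref{prop:sections}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2D}]
The inclusions are the case $n=2$, $m=0$ of Theorem~\ref{thm:main}. Together with $u_t\ge0$ and \eqref{eq:cone}, they show that each small $x\ne0$ belongs to the ice exactly up to a time $\Gamma(x)=-t<0$. They also show that $t\to0$ and $|x|_E=(1+o(1))\rho_2(t)$ as $x\to0$.

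Put $s=|\log t|$. Taking logarithms gives $(\sqrt{2s}+1)^2=4\big|\log|x|\big|+O(1)$, so $\sqrt{2s}=2\big|\log|x|\big|^{1/2}-1+o(1)$. We substitute this into
\[
|x|_E^2=(4+o(1))\,e^{-1-\gamma}\,t\,e^{-\sqrt{2s}}
\]
and solve for $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expansion}]
Since $\alpha=\A(\lambda)$ and $s=2|\log r|$, Propositions~\ref{prop:first} and~\ref{prop:second} give $\alpha=(A_p+o(1))\omega_k(r)$, where
\[
A_p=2Ve^{-1-\gamma}\quad\text{if }k=2,\qquad\qquad A_p=\frac V{2(k-2)}\Big(\frac{\kappa_k}2\Big)^{\frac2{k-2}}\quad\text{if }k\ge3.
\]
As $S\to0$, the convergence is Proposition~\ref{prop:blowup}. The two-sided bound for $u-p$ follows from $\sigma\asymp\alpha$ and \eqref{eq:sup}.

Finally, the functions $\theta_r(x,t):=u_t(rx,r^2t)/\alpha$ are bounded in $Q_2$, and they converge to $1$ away from the axis. So the subcaloric functions $(\theta_r-1)_+$ tend to zero in $L^1(Q_2)$, and hence uniformly in $Q_1$. Thus $\sup_{Q_1}\theta_r\to1$.
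\end{proof}

\subsection{Regularity of the temperature}

This part is independent of Sections~\ref{sec:expansion}--\ref{sec:two}. The idea is that a single point of ice forces the temperature to be small, on average in time, in a small ball around it. That ball then absorbs heat at a rate given by its capacity.

\begin{proof}[Proof of Theorem~\ref{thm:modulus}]
Constants now depend only on $n$ and $\|u\|_{L^\infty}$. By Theorem~\ref{thm:known}(i) we may assume that $r$ is small. We use the variables
\[
y=\frac x{\sqrt{r^2-t}},\qquad s=-\log(r^2-t),\qquad s_0\le s\le s_1:=2|\log r|,
\]
where $s_0$ is a large dimensional constant. They cover times $t\le0$ only. Let $\Theta(y,s):=(\zeta u_t)(x,t)$.

\smallskip\noindent\emph{Step 1.} Since $u\ge0$ and $u(0,0)=0$, the $C^{1,1}$ bound gives
\[
\int_{-1/4}^0u_t(x,t)\,dt\le u(x,0)\le C|x|^2\qquad\text{in }B_{1/2}.
\]
After the change of variables, this implies that for every interval $\mathcal I\subset[s_0,s_1]$ of length at most $2$,
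\begin{equation}\label{eq:cold}
\int_{\mathcal I}\int_{B_\varrho}\Theta\,dy\,ds\le C\varrho^{n+2}\qquad\text{for all }\varrho\le1.
\end{equation}

\smallskip\noindent\emph{Step 2.} We construct a test function. Let $\varphi$ be the radial $C^{1,1}$ function with $\varphi(0)=0$ and $\Delta\varphi=n\chi_{B_1}$. For $|z|\ge1$ we have $\varphi(z)\geq\frac12$ and $z\cdot\nabla\varphi=|z|^{2-n}$. If $n\ge3$ then $\varphi\le\frac32$, and if $n=2$ then $\varphi=\frac12+\log|z|$ outside $B_1$. Set
\[
\phi(y,s):=\varphi(y/\lambda)+\delta|y|^2,
\]
where the decreasing functions $\lambda(s)$ and $\delta(s)$, and a rate $\eps(s)$, are now prescribed:
\begin{align*}
n\ge3:&\qquad\lambda^{n-2}=K/s,&&\delta=c_1\lambda^{n-2},&&\eps=\tfrac n{(n-2)s};\\
n=2:&\qquad\lambda=e^{-L},\ \ L=\sqrt{s/2}-11,&&\delta=1/L,&&\eps=\tfrac1{\sqrt{2s}}.
\end{align*}
We claim that, for suitable dimensional constants $c_1$, $K$ and $s_0$,
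\begin{equation}\label{eq:test}
\phi_s+\LL\phi\le-\eps\phi+C\lambda^{-2}\chi_{B_\lambda}.
\end{equation}
This is clear in $B_\lambda$. Outside $B_\lambda$,
\[
\phi_s+\LL\phi\le-\Big(\frac12+\frac{\dot\lambda}\lambda\Big)\Big(\frac\lambda{|y|}\Big)^{n-2}+\delta\,(2n-|y|^2).
\]

If $n\ge3$, the right-hand side is at most $\lambda^{n-2}\big(-\frac14|y|^{2-n}+c_1(2n-|y|^2)\big)$. For small $c_1$, this is at most $-c_2\lambda^{n-2}(1+|y|^2)$ with a dimensional $c_2>0$. Since $\phi\le2(1+|y|^2)$, we get \eqref{eq:test} by taking $K$ large.

If $n=2$, we have $\dot L\le1/L$, so the right-hand side is at most $-(\frac12-\frac5L)-\frac{|y|^2}L$. On the other hand, $\phi\le L+|y|^2$ outside $B_\lambda$. Also $\eps=\frac1{2(L+11)}$ satisfies $\eps\le\frac1L$ and $\eps L\le\frac12-\frac5L$ once $L\ge110$. This proves \eqref{eq:test}.

\smallskip\noindent\emph{Step 3.} The function $u_t$ is bounded and subcaloric, and $\nabla\zeta$ is supported in $\{|y|\ge e^{s/2}/4\}$. Hence \eqref{eq:test} gives, in the sense of distributions,
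\[
\frac d{ds}\av{\Theta\phi}\le-\eps\av{\Theta\phi}+C\lambda^{-2}\int_{B_\lambda}\Theta\,dy+Ce^{-s}.
\]
The integrating factor is $s^{n/(n-2)}$ if $n\ge3$ and $e^{\sqrt{2s}}$ if $n=2$. In both cases it is comparable to $\lambda^{-n}$. Moreover, $\lambda$ changes by a bounded factor on each interval of unit length. So by \eqref{eq:cold}, each such interval contributes at most a constant to the integrated inequality, and
\[
\av{\Theta\phi}\le Cs\lambda^n\qquad\text{for }s_0\le s\le s_1.
\]

On $\{|y|\ge\sqrt\lambda\}$ we have $\phi\ge\frac12$ if $n\ge3$, and $\phi\ge L/2$ if $n=2$. Therefore
\[
\int_{B_2\setminus B_{\sqrt\lambda}}\Theta\,dy\le C\omega_n(r)\qquad\text{for }s_1-2\le s\le s_1.
\]
By \eqref{eq:cold}, the integral of $\Theta$ over $B_{\sqrt\lambda}$ and over this range of $s$ is at most $C\lambda(s_1)^2\le C\omega_n(r)$. The cylinder $Q_{2r}$ corresponds to a subset of $B_2\times[s_1-2,s_1]$. We conclude that
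\[
\sup_{Q_r}u_t\le C\fint_{Q_{2r}}u_t\le C\omega_n(r).\qedhere
\]
\end{proof}

\end{document}
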